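\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{ex}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Proj}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\cL}{{\mathcal L}}

\begin{document}

\title{Typical and maximal Waring ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Waring rank of a form of degree $d$ is the least number of $d$-th
powers of linear forms of which it is a linear combination. Over the
real or the complex numbers it is known to be at most twice the generic
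rank. We prove that for forms of degree $d\geq 3$ in $n+1\geq 4$
variables the factor two can be replaced by $1+O((n+d)^{-1/5})$. Hence
all the typical real ranks, and even the maximal real and complex ranks,
are asymptotic to the generic rank. This determines the leading term of
the maximal rank in every number of variables.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\K$ be either $\R$ or $\C$. The {\it Waring rank} of a form
$F\in\K[x_0,\dots,x_n]$ of degree $d$ is the least $h$ such that
$F=\lambda_1l_1^d+\dots+\lambda_hl_h^d$, with scalars $\lambda_i$ and
linear forms $l_i$ defined over $\K$. We denote by $r_\K(n,d)$ the {\it
maximal rank} of such a form, and by $r_{gen}(n,d)$ the rank of a general
complex form. A rank which occurs on a non-empty Euclidean open set of
real forms is called {\it typical}. Set $N=\binom{n+d}{d}$. By a count of
parameters all these ranks are at least $N/(n+1)$. Alexander and
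Hirschowitz \cite{AH} proved that $r_{gen}(n,d)=\lceil N/(n+1)\rceil$ for
$d\geq 3$, with four exceptions. The problem we consider is how far above
this value the typical and the maximal ranks can be.

For binary forms the gap is large. The maximal rank is $d$, about twice
the generic one, and Blekherman \cite{Bl} showed that all the values in
between are typical. For complex ternary forms De Paris \cite{DP} proved
that the maximal rank is $d^2/4+O(d)$, about $3/2$ times the generic one.
The lower bound comes from monomials, whose rank was computed by Carlini,
Catalisano and Geramita \cite{CCG}.

In more variables much less is known. General upper bounds have been
given by Bia{\l}ynicki-Birula and Schinzel \cite{BS}, Jelisiejew
\cite{Je}, and Ballico and De Paris \cite{BD}. Asymptotically they are
weaker than the inequality
$$r_\K(n,d)\leq 2\,r_{gen}(n,d)$$
of Blekherman and Teitler \cite{BT}, which has been refined by an
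additive constant in \cite{BHMT}. For forms of higher than generic rank
see \cite{BuT}, and for typical ranks in low degree see \cite{BBO}. As
far as we know, the leading term of $r_\K(n,d)$ for $d\to\infty$ had not
been determined for any $n\geq 3$, nor had that of the largest typical
rank.

In this paper we solve both problems (see Theorem \ref{main} and
Corollary \ref{limits}). The answer is that binary and ternary forms are
the only exceptions. There is an absolute constant $C$ such that
$$r_\K(n,d)\leq \Bigl(1+\frac{C}{(n+d)^{1/5}}\Bigr)\frac{N}{n+1}
\qquad\text{for all } n\geq 3,\ d\geq 3 .$$
In particular, for fixed $n\geq 3$, the maximal ranks and all the typical
ranks are asymptotic to $d^n/(n+1)!$. We also show that De Paris'
asymptotic formula holds over $\R$.

The method is to let the form degenerate to zero. Suppose that the zero
form has a decomposition with $h$ summands at which the sum map is a
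submersion. This decomposition deforms to one of every small form, hence
by homogeneity every form has rank at most $h$. The bound of Blekherman
and Teitler corresponds to the decomposition $0=F-F$, with $F$ general,
in which every tangent space to the Veronese variety is used twice. What
we need instead is a linear relation among powers whose tangent spaces
are almost independent. In the plane no such relation can be efficient
enough, because of the ranks of monomials. In $\Proj^3$ there is one, and
it is indexed by the triangles which contain the centre of a regular
polygon. We carry it to higher dimensions in two steps. First we fill a
linear system with general translates of a single relation, by means of a
lemma of Taveira Blomenhofer and Casarotti \cite{BC}. Then we glue
several linear systems by a toric degeneration.

The plan of the paper is the following. In \S\ref{prelim} we introduce
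regular relations and show that they bound the maximal rank. In
\S\ref{examples} we construct the configurations of points we need. The
gluing is done in \S\ref{degenerations}. In \S\ref{applications} we treat
forms in a fixed number of variables. The lemma on translates, which is
stated in \S\ref{prelim}, is proved in \S\ref{technical}. The main
theorem is proved in \S\ref{final}.

\section{Preliminaries}\label{prelim}

Let $A\subset\Z^n$ be a finite set. We denote by $\cL(A)$ the real vector
space spanned by the Laurent monomials with exponents in $A$, and by
$T=(\R^*)^n$ the real torus. For $h\geq 0$ we consider the {\it sum map}
$$\Phi_A:(\R\times T)^h\to\R^A=\cL(A)^*,\qquad
(\lambda_i,p_i)_{i}\mapsto
\Bigl(\sum_{i=1}^h\lambda_ip_i^\alpha\Bigr)_{\alpha\in A}.$$

\begin{Definition}
A {\it regular relation} of length $h$ for $A$ is a zero of $\Phi_A$ at
which the differential of $\Phi_A$ is surjective. We denote by $\rho(A)$
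the least length of a regular relation for $A$.
\end{Definition}

Explicitly, $(\lambda_i,p_i)_i$ is a regular relation if and only if:
\begin{itemize}
\item[i)] $\sum_i\lambda_if(p_i)=0$ for all $f\in\cL(A)$,
\item[ii)] no non-zero $f\in\cL(A)$ satisfies $f(p_i)=0$ and
$\lambda_i\,df(p_i)=0$ for all $i$.
\end{itemize}

Taking $|A|$ general points and $\lambda_i=0$ one sees that
$\rho(A)\leq|A|$. It is clear that $\rho(A')\leq\rho(A)$ if
$A'\subseteq A$. Moreover $\rho(A)$ does not change under an affine
automorphism of $\Z^n$. Indeed, a translation amounts to multiplying each
$\lambda_i$ by a monomial in $p_i$, and a linear automorphism amounts to
an automorphism of $T$.

We set $\Delta^n_d=\{\alpha\in\N^n:|\alpha|\leq d\}$, where $0\in\N$, and
$\rho(n,d)=\rho(\Delta^n_d)$.

\begin{Proposition}\label{rankbound}
One has $r_\K(n,d)\leq\rho(n,d)$ for both $\K=\R$ and $\K=\C$.
\end{Proposition}

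\begin{proof}
Let $h=\rho(n,d)$. Up to multinomial factors, the components of the sum
map of $\Delta^n_d$ are the coefficients of the form
$$\sum_{i=1}^h\lambda_i(x_0+p_{i1}x_1+\dots+p_{in}x_n)^d .$$
At a regular relation this polynomial map is a submersion, over $\R$ as
well as over $\C$. So its image contains a neighbourhood of the zero
form. Since the image is stable under multiplication by scalars, it
contains all forms.
\end{proof}

\begin{remark}
The underlying principle is that a point where a special fibre has the
expected dimension is a limit of points of the nearby fibres. For its use
with secant lines through a moving centre see \cite[Lemma 3.2]{CMR}.
\end{remark}

We call $A$ {\it homogeneous} if either $A=\Delta^n_d$ or
$A=\Delta^3_m\times\Delta^{n-3}_e$. Then $\cL(A)$ is the space of forms
of degree $d$ on $X=\Proj^n$, respectively of bidegree $(m,e)$ on
$X=\Proj^3\times\Proj^{n-3}$. Its complexification is an irreducible
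representation of $G=GL_{n+1}$, respectively of $G=GL_4\times GL_{n-2}$.

Let $A$ be homogeneous and let $Z\subset X(\R)$ be a finite set, with a
choice of homogeneous coordinates for its points. We say that $Z$ is a
{\it Cayley--Bacharach set}, or a {\it CB-set}, for $A$ if there are real
numbers $\lambda_p$, {\it all different from zero}, such that
$\sum_{p\in Z}\lambda_pf(p)=0$ for all $f\in\cL(A)$. We denote by $c(Z)$
the codimension in $\cL(A)$ of the space of forms which are singular at
all points of $Z$.

We will use the following result from \cite{BC}, whose proof we recall in
\S\ref{technical}.

\begin{Lemma}\label{packing}
Let $W$ be an irreducible representation of a connected complex algebraic
group $G$, and let $U\subseteq W$ be a subspace of dimension $s\geq1$.
There is an integer $j\leq\dim(W)/s+s$ such that $g_1U+\dots+g_jU=W$ for
general $g_1,\dots,g_j\in G$.
\end{Lemma}

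\begin{Proposition}\label{blocks}
Let $A$ be homogeneous and let $Z$ be a CB-set for $A$. One has:
\begin{itemize}
\item[i)] if $c(Z)=|A|$, then $\rho(A)\leq|Z|$,
\item[ii)] if $s$ is an integer with $1\leq s\leq c(Z)$, then
$\rho(A)\leq|Z|\,(|A|/s+s)$.
\end{itemize}
\end{Proposition}

\begin{proof}
For $g\in G(\R)$ the translate $gZ$ is again a CB-set, and it lies in $T$
if $g$ is general. This proves (i).

As for (ii), let $W$ be the complexification of $\cL(A)^*$. The
annihilator in $W$ of the forms singular along $Z$ has dimension $c(Z)$.
Apply Lemma \ref{packing} to an $s$-dimensional subspace of it. Since
$G(\R)$ is Zariski dense in $G$, we find $j\leq|A|/s+s$ real translates
of $Z$, all contained in $T$, such that no non-zero form is singular
along all of them. The sum of the corresponding $j$ relations is a
regular relation of length $j|Z|$.
\end{proof}

\section{Examples of Cayley--Bacharach sets}\label{examples}

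\begin{ex}\label{grids} ({\it Plane grids}).
Let $a=\lfloor(d+3)/2\rfloor$ and $b=\lceil(d+3)/2\rceil$, and let
$Z\subset\R^2$ be the product of a set of $a$ numbers and a set of $b$
numbers. The product of the two divided differences is a functional with
non-zero coefficients at all points of $Z$. It kills $x^iy^j$ unless
$i\geq a-1$ and $j\geq b-1$, in which case $i+j\geq d+1$. So $Z$ is a
CB-set for $\Delta^2_d$.

Since $2a>d$, a polynomial of degree at most $d$ which is singular along
$Z$ vanishes on all the $d+3$ lines of the grid, hence it is zero. Thus
$c(Z)=|\Delta^2_d|$.
\end{ex}

\begin{ex}\label{polygon} ({\it Central triangles}).
Let $k\geq3$ and $\mu=2k+1$. We regard $\Z/\mu$ as the set of vertices of
a regular polygon, so that two distinct vertices have a cyclic distance
between $1$ and $k$. Three distinct vertices cut the polygon into three
arcs. We call the triple {\it central} if each arc has length at most
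$k$.

Choose real linear forms $\ell_a$ on $\Proj^3$, for $a\in\Z/\mu$, any
four of which are linearly independent. Let $H_a$ be the plane
$\ell_a=0$, let $L_{ab}=H_a\cap H_b$, and let $p_{abc}$ be the point
$H_a\cap H_b\cap H_c$. Different triples give different points. We set
$$Z_k=\{p_{abc}:\{a,b,c\}\text{ is central}\}.$$

Consider a pair of vertices at distance $g$, say $\{0,g\}$. A third
vertex $c$ with $g<c\leq2k$ behaves as follows:
\begin{equation}\label{third}
\begin{array}{ll}
g<c\leq k: & \text{the pair $\{0,c\}$ has distance greater than $g$},\\
k<c\leq k+g: & \text{the triple $\{0,g,c\}$ is central},\\
k+g<c\leq 2k: & \text{the pair $\{g,c\}$ has distance greater than $g$}.
\end{array}
\end{equation}
No other value of $c$ gives a central triple. So each of the $\mu$ pairs
at distance $g$ lies in exactly $g$ central triples, and
$$|Z_k|=\frac{\mu}{3}\sum_{g=1}^kg=\frac{k(k+1)(2k+1)}{6}.$$
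By cyclic symmetry, each plane $H_a$ contains $k(k+1)/2$ points of $Z_k$.

These sets belong to the classical family of Pfaffian schemes of
codimension three \cite{BE}. We give direct proofs of the properties we
need.
\end{ex}

\begin{Proposition}\label{central}
In the above setting:
\begin{itemize}
\item[i)] $Z_k$ is a CB-set for forms of any degree $d\leq2k-3$,
\item[ii)] no non-zero form of degree less than $2k$ is singular along
$Z_k$,
\item[iii)] $Z_k$ imposes at least $|Z_k|-\frac32k(k+1)$ independent
conditions on forms of any degree $d\geq2k-5$.
\end{itemize}
\end{Proposition}

\begin{proof}
To prove (i) we may assume $d=2k-3=\mu-4$, because a form of lower degree
can be multiplied by a power of a general linear form. Represent
$p_{abc}$ by the vector defined by
$\ell(p_{abc})=\det(\ell_a,\ell_b,\ell_c,\ell)$ for all linear forms
$\ell$. For a form $f$ of degree $\mu-4$ set
$$R_{abc}(f)=\frac{f(p_{abc})}{\prod_{i\neq a,b,c}\ell_i(p_{abc})}.$$
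This is homogeneous of degree $-1$ in the vector $p_{abc}$, hence it is
alternating in $a,b,c$. We claim that for all $a\neq b$
\begin{equation}\label{lagrange}
\sum_{c\neq a,b}R_{abc}(f)=0.
\end{equation}
Indeed, choose coordinates $(x,y)$ on $L_{ab}$ in which $\ell_c$
restricts to $\kappa_c(x-t_cy)$, with $\kappa_c\neq0$, for all
$c\neq a,b$. Up to a factor independent of $c$, the vector $p_{abc}$ is
$\kappa_c(t_c,1)$. So, again up to such a factor, $R_{abc}(f)$ equals
$f(t_c,1)/\prod_{i\neq a,b,c}(t_c-t_i)$. The sum of these numbers is the
divided difference at $\mu-2$ nodes of a polynomial of degree at most
$\mu-4$, which is zero.

Let $\varphi(a,b)$ be the representative of $b-a$ in the interval
$[-k,k]$, and set
$$\omega_{abc}=\varphi(a,b)+\varphi(b,c)+\varphi(c,a).$$
This is alternating in $a,b,c$. It equals $\pm\mu$ if the triple is
central. Otherwise the triple lies in an arc of length at most $k$, and
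$\omega_{abc}=0$. Summing over ordered triples and using
(\ref{lagrange}), we find
$$\sum_{a,b,c}\omega_{abc}R_{abc}(f)
=3\sum_{a,b}\varphi(a,b)\sum_{c}R_{abc}(f)=0 .$$
The six orderings of a triple give equal terms on the left. Hence this is
a relation whose support is exactly $Z_k$.

To prove (ii), let $f$ be a form of degree less than $2k$ which is
singular along $Z_k$. We show that $f$ vanishes on $L_{ab}$, by
descending induction on the distance $g$ of $a$ and $b$. By
(\ref{third}), the restriction of $f$ to $L_{ab}$ has $g$ double zeros at
points of $Z_k$. It also vanishes at $2(k-g)$ further points, which lie
on lines of pairs at distance greater than $g$. This gives at least $2k$
zeros, so the restriction is zero. Each plane $H_a$ contains $2k$ of the
lines $L_{ab}$. Therefore $f$ vanishes on all the $2k+1$ planes, and
$f=0$.

To prove (iii), discard the points of $Z_k$ on $H_0\cup H_1\cup H_2$,
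which are at most $\frac32k(k+1)$. If $p_{abc}$ is one of the remaining
points, the product of the $\ell_i$ with $i\notin\{0,1,2,a,b,c\}$ has
degree $2k-5$. It is non-zero at $p_{abc}$ and vanishes at all the other
remaining points. So these points impose independent conditions in degree
$2k-5$, hence in all higher degrees.
\end{proof}

\begin{ex}\label{products} ({\it Products of circuits}).
Let $k\geq1$ and $d\geq3$. Let $Y\subset\R^k$ be a set of $k+2$ points,
any $k+1$ of which are affinely independent. It carries a relation with
non-zero coefficients which kills the polynomials of degree at most one.
Similarly $\{0,1\}\subset\R$ carries one which kills the constants. Set
$$Z=Y\times Y\times\{0,1\}^{d-3}\subset\R^\nu,\qquad
\nu=2k+d-3,\qquad |Z|=2^{d-3}(k+2)^2 .$$
The product of the relations kills every monomial of degree less than
$2+2+(d-3)=d+1$. So $Z$ is a CB-set in degree $d$.

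The functions on $Y$ have a basis consisting of one constant, $k$ linear
polynomials and one quadratic polynomial. Those on $\{0,1\}$ have a basis
with degrees $0$ and $1$. In the product basis of the functions on $Z$,
one element has degree $d+1$, exactly $\nu$ have degree $d$, and the
others have smaller degree. Hence $Z$ imposes at least $|Z|-\nu-1$
conditions in degree $d-1$.

Now embed $\R^\nu$ as a coordinate subspace of $\R^n$, with $n>\nu$. Then
$Z$ is a CB-set for $\Delta^n_d$. The $n-\nu$ normal derivatives of a
polynomial of degree at most $d$ restrict to arbitrary polynomials of
degree at most $d-1$ on $\R^\nu$. Therefore
\begin{equation}\label{prodcond}
c(Z)\geq(n-\nu)(|Z|-\nu-1).
\end{equation}
\end{ex}

\section{Degenerations of relations}\label{degenerations}

Cutting a set of monomials by a hyperplane is a familiar way of
estimating the dimension of a linear system or of a secant variety (see
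\cite{Dr}, \cite{Du}). Here we have to preserve an exact linear relation
as well. This is possible because a regular relation survives small
perturbations of the sum map.

\begin{Proposition}\label{cut}
Let $A,B\subset\Z^n$ be finite sets. Suppose there is a function
$w(\alpha)=\langle u,\alpha\rangle+c$, with $u\in\Z^n$ and $c\in\Z$,
which is negative on $A$ and positive on $B$. Then
$\rho(A\cup B)\leq\rho(A)+\rho(B)$.
\end{Proposition}

\begin{proof}
Let $\xi_0$ and $\eta_0$ be regular relations of minimal length for $A$
and $B$. Let $\xi$ and $\eta$ vary in $(\R\times T)^{\rho(A)}$ and
$(\R\times T)^{\rho(B)}$, and write $\Phi_\alpha$ for the component of
index $\alpha$ of a sum map. For $t\in\R$ define a map $\Psi_t$ with
values in $\R^{A\cup B}$ by
$$\Psi_t(\xi,\eta)_\alpha=
\begin{cases}
\Phi_\alpha(\xi)+t^{-w(\alpha)}\Phi_\alpha(\eta)&\text{if }\alpha\in A,\\
t^{w(\alpha)}\Phi_\alpha(\xi)+\Phi_\alpha(\eta)&\text{if }\alpha\in B.
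\end{cases}$$
All the exponents of $t$ are positive integers. The map
$\Psi_0(\xi,\eta)=(\Phi_A(\xi),\Phi_B(\eta))$ vanishes at
$(\xi_0,\eta_0)$ and is a submersion there. By the implicit function
theorem, for small $t\neq0$ the map $\Psi_t$ has a zero at which it is a
submersion.

Fix such a $t$. Let $\eta'$ be obtained from $\eta$ by replacing each
pair $(\lambda,p)$ with
$(t^{-c}\lambda,(t^{-u_1}p_1,\dots,t^{-u_n}p_n))$. Then
$\Phi_\alpha(\eta')=t^{-w(\alpha)}\Phi_\alpha(\eta)$ for every $\alpha$.
So $\Psi_t(\xi,\eta)$ is obtained from $\Phi_{A\cup B}(\xi,\eta')$ by
multiplying the components indexed by $B$ by non-zero constants. Since
$\eta\mapsto\eta'$ is a diffeomorphism, we get a regular relation for
$A\cup B$ of the required length.
\end{proof}

We use this to cut a simplex into prisms.

\begin{Corollary}\label{prisms}
Let $n\geq4$ and $m\geq1$, and set $M=m+1$. For $\gamma\in\N^3$ with
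$M|\gamma|\leq d$ set $e_\gamma=d-M|\gamma|+1$. Then
$$\rho(n,d)\leq6\sum_{M|\gamma|\leq d}
\rho\bigl(\Delta^3_m\times\Delta^{n-3}_{e_\gamma}\bigr).$$
\end{Corollary}

\begin{proof}
Write the elements of $\Delta^n_d$ as
$(\alpha,\beta)\in\N^3\times\N^{n-3}$. First cut $\Delta^n_d$
successively by the hyperplanes $2\alpha_i=2Mj-1$, for $i=1,2,3$ and
$j\geq1$. The non-empty pieces are indexed by the $\gamma$ in the
statement. On the piece of index $\gamma$ one has $\alpha=M\gamma+a$,
with $0\leq a_i\leq m$, and $|\beta|\leq e_\gamma$.

Next cut this piece by the three hyperplanes $2(a_i-a_j)=-1$, for $i<j$.
We get at most six non-empty parts. On each of them, after renumbering
the coordinates, one has $m\geq a_1\geq a_2\geq a_3\geq0$. The unimodular
map $a\mapsto(a_1-a_2,a_2-a_3,a_3)$ takes this set to $\Delta^3_m$. So
each part is equivalent, under an affine automorphism of $\Z^n$, to a
subset of $\Delta^3_m\times\Delta^{n-3}_{e_\gamma}$. Now apply
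Proposition \ref{cut} to each cut.
\end{proof}

\section{Applications to forms in a fixed number of variables}
\label{applications}

In three and four variables a single CB-set is enough.

\begin{Theorem}\label{small}
Let $d\geq2$ and $k=\lceil(d+3)/2\rceil$. Then
$$\rho(2,d)\leq\Bigl\lfloor\frac{(d+3)^2}{4}\Bigr\rfloor,\qquad
\rho(3,d)\leq\frac{k(k+1)(2k+1)}{6}=\frac{d^3}{24}+O(d^2).$$
In particular every real or complex quaternary form of odd degree
$d\geq3$ has rank at most $(d+3)(d+4)(d+5)/24$.
\end{Theorem}

\begin{proof}
Apply part (i) of Proposition \ref{blocks} to the grid of Example
\ref{grids} and to $Z_k$. For the latter the hypotheses hold by parts (i)
and (ii) of Proposition \ref{central}. The last assertion follows from
Proposition \ref{rankbound}.
\end{proof}

For $n\geq4$ and $k\geq5$ we set
\begin{equation}\label{hs}
h=|Z_k|,\qquad
s=\binom{2k-1}{3}+(n-3)\Bigl(h-\frac32k(k+1)\Bigr).
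\end{equation}
Notice that $h-\frac32k(k+1)=h(1-\frac{9}{2k+1})\geq\frac{2}{11}h$, and
that $\binom{2k-1}{3}=4h(1+O(1/k))$. Therefore
\begin{equation}\label{efficiency}
\frac{h}{s}=\frac{1}{n+1}\Bigl(1+O\Bigl(\frac1k\Bigr)\Bigr),
\qquad hs=O(nk^6),
\end{equation}
with absolute implied constants.

If $n\geq7$ we can simply put copies of $Z_k$ in general
three-dimensional subspaces of $\Proj^n$.

\begin{Proposition}\label{seven}
For $n\geq7$ and $d\geq7$ one has, with an absolute implied constant,
$$\rho(n,d)\leq\frac{N}{n+1}\Bigl(1+O\Bigl(\frac1d\Bigr)\Bigr).$$
\end{Proposition}

\begin{proof}
Let $k=\lceil(d+3)/2\rceil\geq5$, so that $d$ is $2k-3$ or $2k-4$.
Consider $Z_k\subset\Proj^3\subset\Proj^n$, which is a CB-set for
$\Delta^n_d$. A form of degree $d$ determines on $\Proj^3$ its
restriction and $n-3$ normal derivatives of degree $d-1\geq2k-5$, and
these can be assigned arbitrarily. If the form is singular along $Z_k$,
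the restriction is zero by part (ii) of Proposition \ref{central}, and
the normal derivatives vanish on $Z_k$. Since
$\binom{d+3}{3}\geq\binom{2k-1}{3}$, part (iii) of the same proposition
gives $c(Z_k)\geq s$. By Proposition \ref{blocks} and
(\ref{efficiency}),
$$\rho(n,d)\leq\frac{N}{n+1}
\Bigl(1+O\Bigl(\frac1d+\frac{n^2d^6}{N}\Bigr)\Bigr).$$
It remains to see that $n^2d^7=O(N)$. If $n,d\geq9$, this follows from
$N\geq\max(n,d)^9/9!$. If one of $n,d$ is $7$ or $8$, it follows from
$N\geq\max(n,d)^7/7!$.
\end{proof}

For $n=4,5,6$ the error term $hs$ in this argument is too large. We make
it smaller by working on thin prisms.

\begin{Proposition}\label{middle}
Let $\epsilon_4=1/4$ and $\epsilon_5=\epsilon_6=1/2$. For $n=4,5,6$ one
has
$$\rho(n,d)\leq\frac{N}{n+1}\bigl(1+O(d^{-\epsilon_n})\bigr).$$
\end{Proposition}

\begin{proof}
We may assume that $d$ is large. Let $m=2k-3$ with $k\geq5$ and
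$m\leq d$, and set $M=m+1$. For $e\geq1$ consider
$A=\Delta^3_m\times\Delta^{n-3}_e$ and
$$Z=Z_k\times\{y\}\subset\Proj^3\times\Proj^{n-3},$$
where $y$ is a real point. This is a CB-set for $A$. The restriction of a
form of bidegree $(m,e)$ to $\Proj^3\times\{y\}$ and its $n-3$ normal
derivatives are arbitrary forms of degree $m$. As in the previous proof
we get $c(Z)\geq s$, whence
$$\rho(A)\leq\frac hs\binom{m+3}{3}\binom{e+n-3}{n-3}+hs .$$

We insert this in Corollary \ref{prisms}. There are $O(d^3/m^3)$ indices
$\gamma$, and $6\binom{m+3}{3}=M^3(1+O(1/m))$. Moreover
$$\sum_{M|\gamma|\leq d}M^3\binom{e_\gamma+n-3}{n-3}
\leq\binom{d+3M+n}{n}=N\Bigl(1+O\Bigl(\frac md\Bigr)\Bigr).$$
Indeed, the left hand side counts the points $(M\gamma+a,\beta)\in\N^n$
with $0\leq a_i\leq m$ and $|\beta|\leq e_\gamma$. These are distinct and
lie in $\Delta^n_{d+3M}$. Taking (\ref{efficiency}) into account, we find
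$$\rho(n,d)\leq\frac{N}{n+1}
\Bigl(1+O\Bigl(\frac1m+\frac md\Bigr)\Bigr)+O(d^3m^3).$$
Since $N\geq d^n/n!$, the relative error is $O(1/m+m/d+m^3/d^{n-3})$. The
assertion follows by taking for $m$ an odd integer nearest to
$d^{\epsilon_n}$.
\end{proof}

\section{A technical result}\label{technical}

In this section we prove Lemma \ref{packing}. The argument is the
stationarity argument of Taveira Blomenhofer and Casarotti \cite{BC},
which in turn goes back to \AA dlandsvik \cite{Ad}.

\begin{proof}[Proof of Lemma \ref{packing}]
For $\mathbf g=(g_1,\dots,g_j)\in G^j$ set
$S(\mathbf g)=g_1U+\dots+g_jU$. Let $w_j$ be its dimension for general
$\mathbf g$, and let $a_j=w_{j+1}-w_j$. For general $(g_0,\mathbf g)$ one
has
$$\dim\bigl(g_0U\cap S(\mathbf g)\bigr)=s-a_j .$$
Hence $s=a_0\geq a_1\geq\dots\geq0$. We claim that if $a_j=a_{j+1}<s$,
then $w_j=\dim W$.

Let $g_0,\dots,g_{j+1}$ be general. By the equality of dimensions, the
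intersection of $g_0U$ with $g_1U+\dots+g_{j+1}U$ does not change if any
one of the $j+1$ summands is omitted. By exchanging one entry at a time,
we deduce that for general $(g_0,\mathbf g,\mathbf g')\in G^{2j+1}$
$$g_0U\cap S(\mathbf g)=g_0U\cap S(\mathbf g')\neq0 .$$
Fix a general $(g_0,\mathbf g')$ and a non-zero vector
$v\in g_0U\cap S(\mathbf g')$. Then $v\in S(\mathbf g)$ for all
$\mathbf g$ in a dense open subset $\Omega$ of $G^j$. Take
$\mathbf g\in\Omega$. The elements $\gamma\in G$ such that
$\gamma^{-1}\mathbf g\in\Omega$ form a non-empty open set, and for them
$\gamma v\in S(\mathbf g)$. Since $G$ is connected, $S(\mathbf g)$
contains the whole orbit of $v$. Since $W$ is irreducible,
$S(\mathbf g)=W$. This proves the claim.

Now the value $s$ occurs at most $\dim(W)/s$ times among the $a_j$. By
the claim, each of the values $1,\dots,s-1$ occurs at most once. So
$a_j=0$ for some $j\leq\dim(W)/s+s$. Then $a_{j+1}=0$ too, and the claim
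gives $w_j=\dim W$.
\end{proof}

\section{The asymptotic value of the typical and maximal ranks}
\label{final}

We can now prove our main result.

\begin{Theorem}\label{main}
There is an absolute constant $C$ such that, for all $n\geq3$ and
$d\geq3$, and for both $\K=\R$ and $\K=\C$,
$$\frac{1}{n+1}\binom{n+d}{d}\leq r_\K(n,d)\leq
\Bigl(1+\frac{C}{(n+d)^{1/5}}\Bigr)\frac{1}{n+1}\binom{n+d}{d}.$$
The same inequalities hold for every typical rank of real forms of degree
$d$ in $n+1$ variables.
\end{Theorem}

The only range which has not been covered yet is the one in which the
degree is very small with respect to the number of variables.

\begin{Proposition}\label{lowdegree}
For $3\leq d\leq\max(7,n^{1/5})$ one has, with an absolute implied
constant,
$$\rho(n,d)\leq\frac{N}{n+1}\bigl(1+O(n^{-1/5})\bigr).$$
\end{Proposition}

\begin{proof}
Since $\rho(n,d)\leq N$, we may assume that $n$ is large. Let $Z$ be the
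set of Example \ref{products} with $k=\lfloor n^{1/5}\rfloor$. Then
$\nu=O(n^{1/5})$ and $(\nu+1)/|Z|=O(1/k)$. By (\ref{prodcond}) we can
apply Proposition \ref{blocks} with $s=(n-\nu)(|Z|-\nu-1)$. We obtain
$$\frac{n+1}{N}\rho(n,d)\leq
\frac{(n+1)|Z|}{s}+\frac{(n+1)|Z|s}{N}
\leq1+O(n^{-1/5})+O\Bigl(\frac{4^dk^4n^2}{N}\Bigr).$$
One has $4^d/N\leq4^dd!/n^d$. The right hand side does not increase with
$d$ as long as $4d\leq n$, so it is at most $384/n^3$. Hence the last
error term is $O(k^4/n)=O(n^{-1/5})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The forms of rank at most $h$ depend on at most $h(n+1)$ parameters. This
gives the lower bound, for the typical ranks as well as for the maximal
ones. Every typical rank is at most $r_\R(n,d)$. So, by Proposition
\ref{rankbound}, it suffices to prove the upper bound for $\rho(n,d)$.

For $n=3$ it follows from Theorem \ref{small}, and for $n=4,5,6$ from
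Proposition \ref{middle}. Let $n\geq7$. If $d\geq\max(7,n^{1/5})$, then
$n+d\leq2d^5$ and we apply Proposition \ref{seven}. Otherwise
$n+d\leq2n$ and we apply Proposition \ref{lowdegree}.
\end{proof}

\begin{Corollary}\label{limits}
For fixed $n$, and for both $\K=\R$ and $\K=\C$, one has
$$\lim_{d\to\infty}\frac{r_\K(n,d)}{r_{gen}(n,d)}=
\begin{cases}2&\text{if }n=1,\\ 3/2&\text{if }n=2,\\
1&\text{if }n\geq3.\end{cases}$$
If $n=3$ or $n\geq7$, then $r_\K(n,d)=d^n/(n+1)!+O(d^{n-1})$.
\end{Corollary}

\begin{proof}
By \cite{AH}, $r_{gen}(n,d)$ is asymptotic to $d^n/(n+1)!$. For $n=1$ it
is well known that $r_\K(1,d)=d$ (see \cite{Bl}, \cite{BT}).

Let $n=2$. By \cite{CCG}, the monomial $x_0x_1^bx_2^c$ with $b,c\geq1$
has complex rank $(b+1)(c+1)$, and its real rank is at least as large.
Together with Theorem \ref{small} and Proposition \ref{rankbound}, this
gives for $d\geq3$
$$\Bigl\lfloor\frac{(d+1)^2}{4}\Bigr\rfloor\leq r_\K(2,d)\leq
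\Bigl\lfloor\frac{(d+3)^2}{4}\Bigr\rfloor .$$
Over $\C$ this case is due to De Paris \cite{DP}.

For $n\geq3$ the limit follows from Theorem \ref{main}. The last
assertion follows from Theorem \ref{small} and Propositions \ref{seven}
and \ref{rankbound}.
\end{proof}

\begin{remark}
These results concern leading terms, and we do not claim that the error
terms are optimal. They do not give the exact value of $r_\K(n,d)$, nor
do they decide for which $(n,d)$ there is more than one typical rank. For
ternary forms they place the largest typical rank between $d^2/6$ and
$d^2/4+O(d)$, and we do not know its leading term.
\end{remark}

\begin{thebibliography}{BHMT}

\bibitem[\AA d]{Ad} B. \AA dlandsvik, {\it Varieties with an extremal
number of degenerate higher secant varieties}, J. Reine Angew. Math.
{\bf 392} (1988).

\bibitem[AH]{AH} J. Alexander, A. Hirschowitz, {\it Polynomial
interpolation in several variables}, J. Algebraic Geom. {\bf 4} (1995).

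\bibitem[BD]{BD} E. Ballico, A. De Paris, {\it Generic power sum
decompositions and bounds for the Waring rank}, Discrete Comput. Geom.
{\bf 57} (2017).

\bibitem[BBO]{BBO} A. Bernardi, G. Blekherman, G. Ottaviani, {\it On real
typical ranks}, Boll. Unione Mat. Ital. {\bf 11} (2018).

\bibitem[BS]{BS} A. Bia{\l}ynicki-Birula, A. Schinzel, {\it
Representations of multivariate polynomials by sums of univariate
polynomials in linear forms}, Colloq. Math. {\bf 112} (2008).

\bibitem[Bl]{Bl} G. Blekherman, {\it Typical real ranks of binary forms},
Found. Comput. Math. {\bf 15} (2015).

\bibitem[BT]{BT} G. Blekherman, Z. Teitler, {\it On maximum, typical and
generic ranks}, Math. Ann. {\bf 362} (2015).

\bibitem[BE]{BE} D. Buchsbaum, D. Eisenbud, {\it Algebra structures for
finite free resolutions, and some structure theorems for ideals of
codimension $3$}, Amer. J. Math. {\bf 99} (1977).

\bibitem[BHMT]{BHMT} J. Buczy\'nski, K. Han, M. Mella, Z. Teitler, {\it
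On the locus of points of high rank}, Eur. J. Math. {\bf 4} (2018).

\bibitem[BuT]{BuT} J. Buczy\'nski, Z. Teitler, {\it Some examples of
forms of high rank}, Collect. Math. {\bf 67} (2016).

\bibitem[CCG]{CCG} E. Carlini, M. V. Catalisano, A. V. Geramita, {\it The
solution to the Waring problem for monomials and the sum of coprime
monomials}, J. Algebra {\bf 370} (2012).

\bibitem[CMR]{CMR} C. Ciliberto, M. Mella, F. Russo, {\it Varieties with
one apparent double point}, J. Algebraic Geom. {\bf 13} (2004).

\bibitem[DP]{DP} A. De Paris, {\it The asymptotic leading term for
maximum rank of ternary forms of a given degree}, Linear Algebra Appl.
{\bf 500} (2016).

\bibitem[Dr]{Dr} J. Draisma, {\it A tropical approach to secant
dimensions}, J. Pure Appl. Algebra {\bf 212} (2008).

\bibitem[Du]{Du} M. Dumnicki, {\it Cutting diagram method for systems of
plane curves with base points}, Ann. Polon. Math. {\bf 90} (2007).

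\bibitem[Je]{Je} J. Jelisiejew, {\it An upper bound for the Waring rank
of a form}, Arch. Math. (Basel) {\bf 102} (2014).

\bibitem[TBC]{BC} A. Taveira Blomenhofer, A. Casarotti, {\it
Nondefectivity of invariant secant varieties}, arXiv:2312.12335.

\end{thebibliography}

\end{document}
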